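# Converge Faster: Quasi-Polynomial Algorithms for Simulation Distances and Maximum-Norm Fixed Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulation preorders on probabilistic automata can be decided in polynomial time, by maximum flows or by linear programming. Their quantitative versions, the simulation and bisimilarity distances, have resisted efficient computation. This paper shows that these distances can be computed exactly in deterministic quasi-polynomial time, with or without discounting and with or without combined transitions. The result follows from a general theorem. For every map $F:[0,1]^N\to[0,1]^N$ that is nonexpansive in the maximum norm, a point $x$ with $\|F(x)-x\|_\infty\le 2^{-b}$ can be found with $(2+b/\log N)^{O(\log N)}$ evaluations of $F$ and bit operations, in polynomial space. The map is a black box and need not be monotone. The earlier time bounds we know of for this problem are exponential in $b$ or in a power of $N$. We also show that a polynomial algorithm for the distances would solve simple stochastic games in polynomial time.

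*Keywords:* probabilistic automata, simulation distance, bisimilarity distance, contraction, fixed point, quasi-polynomial time.

## 1. Introduction

A standard way to verify a large system is to replace it by a smaller one that simulates it. For probabilistic systems, a step leads to a distribution, and distributions are matched by weight functions [JL91, SL95]. Finding a weight function is a maximum flow problem [BEM00]. Zhang, Hermanns, Eisenbrand and Jansen [ZHEJ08] reuse flows between rounds of refinement and obtain the strong simulation preorder in time $O(m^2n)$, for $n$ states and transitions of total size $m$. They treat combined transitions by linear programming.

These preorders are brittle. An arbitrarily small change to one probability can destroy a simulation, and the probabilities of a model are usually estimates. The usual remedy is to measure how far one state is from simulating another, or from being bisimilar to it [DGJP04, DCPP06, AMRS08]. The networks stay the same, but an edge now has a cost, namely the distance between its two ends. One round of refinement becomes a collection of minimum-cost flow problems and still takes polynomial time.

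The difficulty lies in the number of rounds. A relation can shrink only $n^2$ times, whereas distances can need exponentially many rounds even to come close to their limit. For Markov chains a single linear program avoids the iteration [CBW12]. With nondeterminism, a maximum over transitions alternates with a minimum over flows, and that approach fails.

We attack the number of rounds directly. The only property of a round that our main algorithm uses is that it does not increase distances in the maximum norm. For any such map on $[0,1]^N$, we find a $2^{-b}$-approximate fixed point using

$$(2+b/\log N)^{O(\log N)}$$

evaluations and bit operations (Theorems 4.6 and 4.7). The bound is quasi-polynomial in $N$ and $b$. It is $N^{O(\log\log N)}$ when $b$ is polylogarithmic in $N$.

The idea is as follows. One evaluation suggests a direction for every coordinate. The suggestion is reliable only for the coordinates whose error is within a tiny margin of the largest error. We enlarge this margin recursively, by walking along directions obtained for smaller margins. The steps of the walk are computed cheaply and may be wrong. A wrong step, however, implies that most of the relevant coordinates have nearly equal errors, and then one further call determines all their directions at once. To prevent wrong steps from doing lasting harm, the cheap calls are biased towards undoing the displacement of the walk so far. This bias makes monotonicity unnecessary.

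It follows that the distances of an automaton $\mathcal M$ with $n$ states can be computed exactly in time $|\mathcal M|^{O(\log n)}$, where $|\mathcal M|$ is its encoding length (Theorem 5.2). We do not reach polynomial time. Theorem 5.3 shows that doing so would settle the complexity of simple stochastic games, which has been open since Condon's work [Con92].

**Related Works.** Simulation on transition systems needs essentially quadratic time under the strong exponential time hypothesis [GM24]. Much less is known about distances. Chatterjee *et al.* [CAMR08] gave polynomial-space procedures for metrics on Markov decision processes and turn-based games. Fu [Fu12] placed the threshold problem for the former in $\mathrm{NP}\cap\mathrm{coNP}$. For probabilistic automata, van Breugel and Worrell [BW14] proved membership in PPAD, and Bacci *et al.* [BBL+21] developed policy iteration. None of these results gives a quasi-polynomial bound.

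For general nonexpansive maps, Shellman and Sikorski [SS03] use $O(b^N)$ evaluations. Chen, Li and Yannakakis [CLY24] showed that polynomially many evaluations suffice, but they spend exponential time choosing the points. Feodorov and Haslebacher [FH26] lowered the exponent in the running time to roughly $\sqrt N$.

Quasi-polynomial algorithms for parity games begin with Calude *et al.* [CJK+17]. Our recursion makes several calls with a reduced budget and a single call with the full budget, a pattern due to Parys [Par19]. We also give each coordinate two masses and measure progress by their product. That device, including the reweighting after the full-budget call, is not ours. We recall it from OpenAI's quasi-polynomial algorithm for mean-payoff games [Ope26]. As we recall them, that algorithm and its extension to turn-based stochastic games compare subsolutions and supersolutions of a monotone operator. We claim no priority for those games. Our contributions are the displacement rule, the resulting theorem for arbitrary nonexpansive maps, and the results on distances. The preprints [FH26, Ope26] are cited from memory, and no proof below depends on them.

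**Outline of the Paper.** Section 2 defines the models and distances, and Section 3 states the fixed point problem. Section 4 contains the main algorithm. Section 5 applies it to distances, and Section 6 concludes.

## 2. Preliminaries

We introduce the models in Subsection 2.1 and the distances in Subsection 2.2. Throughout, $\|\cdot\|$ is the maximum norm and vectors are ordered coordinatewise.

### 2.1. Markov Models

A *distribution* on a finite set $S$ is a function $\mu:S\to[0,1]$ whose values sum to at most $1$. As in [ZHEJ08], the missing probability is assigned to an auxiliary element $\bot$, and $S_\bot=S\cup\{\bot\}$.

**Definition 2.1.** A *probabilistic automaton* (PA) $\mathcal M$ consists of a set $S$ of $n$ states, a labelling $L$ of the states, and finitely many transitions $s\xrightarrow{\alpha}\mu$, where $\alpha$ is an action and $\mu$ is a distribution on $S$.

We write $Act(s)$ for the set of actions of the transitions leaving $s$. A *combined* $\alpha$-transition of $s$ leads to a convex combination of the distributions $\mu$ with $s\xrightarrow{\alpha}\mu$.

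We also fix a discount factor $\lambda\in(0,1]$, where $\lambda=1$ is the undiscounted case. All probabilities and $\lambda$ are rationals written in binary, and $|\mathcal M|$ is the length of the whole input.

### 2.2. Simulation Relations and Distances

A *coupling* of $\mu$ and $\nu$ is a nonnegative function $\Delta$ on $S_\bot\times S_\bot$ with marginals $\mu$ and $\nu$. It is a *weight function* for $R\subseteq S\times S$ if its support lies in $R\cup(\{\bot\}\times S_\bot)$.

The relation $R$ is a *strong simulation* if, whenever $s\mathrel Rt$, the labels of $s$ and $t$ agree and every $s\xrightarrow{\alpha}\mu$ is matched by some $t\xrightarrow{\alpha}\nu$ such that $\mu,\nu$ have a weight function for $R$. If $t$ may use combined transitions, $R$ is a *strong probabilistic simulation*.

For $d\in[0,1]^{S\times S}$, put $d(\bot,v)=0$ for $v\in S_\bot$ and $d(u,\bot)=1$ for $u\in S$. Let

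$$K_d(\mu,\nu)=\min_\Delta\sum_{u,v\in S_\bot}\Delta(u,v)\,d(u,v),$$

where $\Delta$ ranges over the couplings of $\mu$ and $\nu$.

**Definition 2.2.** The *simulation operator* $H$ on $[0,1]^{S\times S}$ is defined as follows. If $L(s)\ne L(t)$ or $Act(s)\not\subseteq Act(t)$, then $H(d)(s,t)=1$. Otherwise

$$H(d)(s,t)=\lambda\cdot\max_{s\xrightarrow{\alpha}\mu}\ \min_{t\xrightarrow{\alpha}\nu}K_d(\mu,\nu),$$

where an empty maximum is $0$. The *bisimulation operator* assigns $\max\{H(d)(s,t),H(d)(t,s)\}$ to $(s,t)$. Each operator has a variant in which $t$ may use combined transitions. The four *distances* of $\mathcal M$ are the least fixed points of these four operators.

Call a map on $[0,1]^N$ *$D$-piecewise* if each coordinate is a finite maximum of finite minima of functions $x\mapsto c+\sum_jp_jx_j$, each of which satisfies two conditions:

- $c,p_j\ge0$ and $c+\sum_jp_j\le1$;
- $c,p_1,\dots,p_N$ have a common denominator of at most $D$.

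Such a map sends $[0,1]^N$ into itself, is monotone, and does not increase distances in the maximum norm. By the Knaster–Tarski theorem it has a least fixed point, which lies below every $x$ whose image is at most $x$.

**Lemma 2.3.** *Each of the four operators can be evaluated in polynomial time. Each is $D$-piecewise for an integer $D=2^{\mathrm{poly}(|\mathcal M|)}$ that is computable in polynomial time.*

*Proof.* The couplings of $\mu$ and $\nu$ form a polytope. For combined transitions, add the coefficients of the convex combination as variables; the constraints remain linear. In both cases the polytope has a description of polynomial size and does not depend on $d$. Evaluation therefore amounts to polynomially many linear programs.

Each minimum is attained at a vertex. A vertex contributes the function

$$d\mapsto\lambda\sum_{u\in S}\Delta(u,\bot)+\lambda\sum_{u,v\in S}\Delta(u,v)\,d(u,v).$$

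Its coefficients are nonnegative and sum to at most $1$. Cramer's rule gives the bound on their common denominator. ∎

The simulation distances vanish exactly on the corresponding preorders. A coupling of cost zero is a weight function for the relation $\{d=0\}$, so this relation is a simulation. Conversely, if $R$ is a simulation and $e$ is the indicator of its complement, then $H(e)\le e$, and hence $d\le e$.

**Example 2.4.** Let $\lambda=1$, and let $s,t$ have the same label. State $t$ loops with probability $1$. State $s$ loops with probability $1-p$ and otherwise moves to a state with a different label. Starting from $0$, after $j$ rounds the value at $(s,t)$ is at most $1-(1-p)^j$, while the distance is $1$. Reaching $1/2$ takes $\Omega(1/p)$ rounds, which is exponential in the input length when $p$ is a negative power of two.

## 3. Fixed Point Problems

A map $F:[0,1]^N\to[0,1]^N$ is *nonexpansive* if $\|F(x)-F(y)\|\le\|x-y\|$ for all $x,y$. Let $N\ge2$ and $\varepsilon=2^{-b}$ for an integer $b\ge1$. The task is to find $x$ with $\|F(x)-x\|\le\varepsilon$. Put

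$$\gamma=\varepsilon/4,\qquad\delta=\varepsilon^2/64.$$

An *evaluation* at a dyadic point $x$ returns a vector within distance $\delta$ of $F(x)$, with $O(b)$ bits per coordinate. We have no other access to $F$.

For $q\in\mathbb R^N$, let $\bar q$ be obtained by clipping each coordinate to $[0,1]$. The map

$$G(q)=(1-\gamma)F(\bar q)$$

contracts $\mathbb R^N$ by the factor $1-\gamma$. By Banach's theorem it has a unique fixed point $z$, and $z\in[0,1]^N$. The point $z$ is used only in the analysis.

## 4. Algorithms for Finding Fixed Points

Subsection 4.1 describes what one evaluation reveals about $z$. Subsection 4.2 amplifies this information.

### 4.1. Basic Algorithm

A *literal* is a pair $(i,s)$ with $1\le i\le N$ and $s\in\{-1,+1\}$. Its *value* at $q$ is $s(z_i-q_i)$. The largest value of a literal is

$$r(q)=\|z-q\|.$$

**Definition 4.1.** The *slack* of $(i,s)$ at $q$ is $r(q)-s(z_i-q_i)$. Let $A_\theta(q)$ be the set of literals whose slack at $q$ is at most $\theta$. A vector $\sigma\in\{-1,+1\}^N$ is *$\theta$-correct at $q$* if $\sigma_i=s$ for all $(i,s)\in A_\theta(q)$.

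If $A_\theta(q)$ contains both literals of some coordinate, then no vector is $\theta$-correct at $q$. This will be our termination argument.

**Algorithm 1.** One evaluation.

```
Probe(q)
1  evaluate F at the clipped point q̄, and let g be (1 − γ) times the result
2  if ‖g − q‖ ≤ ε/2 then halt the whole computation with output q̄
3  return σ, where σ_i = +1 if g_i ≥ q_i, and σ_i = −1 otherwise
```

**Lemma 4.2.** *If* Probe$(q)$ *halts, then $\|F(\bar q)-\bar q\|\le\varepsilon$. Otherwise it returns a vector that is $\delta$-correct at $q$.*

*Proof.* We have $\|g-G(q)\|\le\delta\le\varepsilon/4$. Suppose the procedure halts. Since $G(q)$ lies in the cube,

$$\|G(q)-\bar q\|\le\|G(q)-q\|\le\varepsilon/2+\delta.$$

Together with $\|F(\bar q)-G(q)\|\le\gamma$, this gives the first claim.

Otherwise $\varepsilon/4<\|G(q)-q\|\le\|G(q)-z\|+\|z-q\|\le2r(q)$. Hence $\gamma r(q)>\varepsilon^2/32=2\delta$. For $(i,s)\in A_\delta(q)$,

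$$s(G(q)_i-q_i)=s(z_i-q_i)-s(z_i-G(q)_i)\ge r(q)-\delta-(1-\gamma)r(q)>\delta.$$

Thus $s(g_i-q_i)>0$, and $\sigma_i=s$. ∎

**Lemma 4.3.** *Let $p,p'\in\mathbb R^N$ and $h>0$.*

1. *Passing from $p$ to $p'$ changes $r$ by at most $\|p-p'\|$ and each slack by at most $2\|p-p'\|$.*
2. *If $\sigma$ is $2h$-correct at $p$ and $p'=p+h\sigma$, then $r(p')=r(p)-h$ and no slack increases.*

*Proof.* Each value changes by at most $\|p-p'\|$, which gives (1).

In (2), the value of each literal in $A_{2h}(p)$ drops by exactly $h$. These include the literals of value $r(p)$. Every other literal has value below $r(p)-2h$ at $p$, and so below $r(p)-h$ at $p'$. Therefore $r(p')=r(p)-h$. No value drops by more than $h$, so no slack increases. ∎

The two lemmas give a basic algorithm: repeat $q\leftarrow q+\frac\delta2\,\mathrm{Probe}(q)$. Each step reduces $r$ by $\delta/2$, so from the centre of the cube it halts within $O(1/\varepsilon^2)$ steps. Longer steps require vectors that are correct for larger margins.

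### 4.2. An Improved Algorithm

A *mass function* $a$ assigns a positive number to every literal. For a set $X$ of literals, $a(X)$ is the sum of their masses.

The procedure Direction$(q,\theta,a,k)$ of Algorithm 2 computes a $\theta$-correct vector at $q$, provided that the *promise*

$$a\big(A_{12\theta}(q)\big)\le1\tag{1}$$

holds. The procedure cannot test the promise, and some recursive calls will violate it. Such calls still terminate, but their answers may be wrong.

The *budget* $k$ is a nonnegative integer. Every call satisfies

$$(5/4)^k\,a(i,+1)\,a(i,-1)>1\qquad\text{for all }i.\tag{2}$$

**Algorithm 2.** The improved algorithm.

```
FixedPoint
    K ← the least integer with (5/4)^K > 4N²
    a(i,s) ← 1/(2N) for every literal (i,s)
    Direction((1/2,…,1/2), 1, a, K)

Direction(q, θ, a, k)
 1  if θ ≤ δ then return Probe(q)
 2  if k = 0 then return σ, where σ_i is a sign minimising a(i,σ_i)
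 3  h ← θ/64 and p^0 ← q
 4  for j = 0,…,191 do
 5      for every literal (i,s):
            a^j(i,s) ← (5/4)·a(i,s)   if s·(p^j_i − q_i) ≥ 0
            a^j(i,s) ← a(i,s)         otherwise
 6      σ^j ← Direction(p^j, 2h, a^j, k−1)
 7      p^(j+1) ← p^j + h·σ^j
 8  p ← p^192 and τ ← Direction(p, θ/2, a, k)
 9  for every i:
            a'(i, τ_i) ← (1/2)·a(i, τ_i)
            a'(i,−τ_i) ← (5/2)·a(i,−τ_i)
10  ρ ← Direction(q, θ, a', k−1)
11  return σ, where σ_i = sign(p_i − q_i) if |p_i − q_i| ≥ 2θ,
                and σ_i = ρ_i otherwise
```

Lines 3–7 perform the walk, and line 5 is the displacement rule. Line 8 is the only call that keeps the budget.

**Lemma 4.4.** *Every call made during* FixedPoint *satisfies (2), and the computation terminates.*

*Proof.* The first call satisfies (2) by the choice of $K$. Line 5 multiplies at least one of the two masses of each coordinate by $5/4$ and decreases neither. Line 9 multiplies their product by $\frac12\cdot\frac52=\frac54$. So (2) passes to the calls in lines 6 and 10. Line 8 changes neither $a$ nor $k$.

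No recursive call increases $k$ or $\theta$, and each one decreases $k$ or halves $\theta$. Lines 1 and 2 therefore bound the depth of the recursion. ∎

The next lemma is the core of the paper.

**Lemma 4.5.** *If a call* Direction$(q,\theta,a,k)$ *satisfies (1) and (2) and returns a vector, then that vector is $\theta$-correct at $q$.*

*Proof.* We use induction on the height of the call in the recursion tree. Put $B=A_{12\theta}(q)$, so that $a(B)\le1$.

For line 1, the claim follows from Lemma 4.2. For line 2, let $(i,s)\in A_\theta(q)$. Then $a(i,s)\le1$, and (2) with $k=0$ gives $a(i,-s)>1$. Hence $\sigma_i=s$.

Now suppose the call returns in line 11. The walk stays within distance $192h=3\theta$ of $q$. By Lemma 4.3(1),

$$A_{6\theta}(p^j)\subseteq B\qquad(0\le j\le192).\tag{3}$$

In particular, the call in line 8 satisfies its promise. By induction, $\tau$ is $\theta/2$-correct at $p$.

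Every $(i,s)\in A_\theta(q)$ satisfies

$$s(p_i-q_i)=s(z_i-q_i)-s(z_i-p_i)\ge r(q)-\theta-r(p).\tag{4}$$

Call step $j$ *good* if $\sigma^j$ is $2h$-correct at $p^j$, and *bad* otherwise. We distinguish two cases.

**Case 1: all steps are good.** Lemma 4.3(2) gives $r(p)=r(q)-3\theta$. By (4), every $(i,s)\in A_\theta(q)$ has $s(p_i-q_i)\ge2\theta$. Line 11 therefore sets $\sigma_i=s$, regardless of $\rho$.

**Case 2: some step is bad.** Let $j$ be the last bad step, and put $X=A_{24h}(p^j)$. By (3), $X\subseteq B$. By induction, the call in line 6 at step $j$ violated its promise, so

$$a^j(X)>1.\tag{5}$$

We derive two facts from (5).

*(a) The displacement test in line 11 gives no wrong sign on $A_\theta(q)$.*

Since $a(X)\le a(B)\le1$, line 5 must have increased the mass of some $(i',s')\in X$. Thus $s'(p^j_{i'}-q_{i'})\ge0$, and

$$r(p^j)\le s'(z_{i'}-p^j_{i'})+24h\le s'(z_{i'}-q_{i'})+24h\le r(q)+24h.$$

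Step $j$ increases $r$ by at most $h$, and all later steps decrease it. Hence $r(p)\le r(q)+25h$. By (4), every $(i,s)\in A_\theta(q)$ satisfies

$$s(p_i-q_i)\ge-\theta-25h>-2\theta.$$

So if $|p_i-q_i|\ge2\theta$, then the sign of $p_i-q_i$ is $s$.

*(b) The vector $\rho$ is $\theta$-correct at $q$.*

Step $j$ increases each slack by at most $2h$, and the later steps increase none. Since $26h\le\theta/2$, we get $X\subseteq A_{\theta/2}(p)$. Hence $\tau_i=s$ for every $(i,s)\in X$, and line 9 halves the mass of every literal in $X$.

Since $a^j\le\frac54a$, inequality (5) gives $a(X)>4/5$. Therefore

$$a'(B)\le\tfrac12a(X)+\tfrac52\,a(B\setminus X)\le\tfrac12a(X)+\tfrac52\big(1-a(X)\big)=\tfrac52-2a(X)<1.$$

The call in line 10 thus satisfies its promise, and (b) follows by induction.

By (a) and (b), both alternatives of line 11 give $\sigma_i=s$ for every $(i,s)\in A_\theta(q)$. ∎

We can now establish the correctness and the complexity of the algorithm.

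**Theorem 4.6.** *For every nonexpansive $F:[0,1]^N\to[0,1]^N$, the algorithm* FixedPoint *outputs a point $x\in[0,1]^N$ with $\|F(x)-x\|\le2^{-b}$.*

*Proof.* The initial masses sum to $1$, so the first call satisfies (1). At the centre $q$ of the cube, every literal has a value in $[-\frac12,\frac12]$. Hence $A_1(q)$ contains all literals, and no vector is $1$-correct at $q$.

By Lemma 4.5, the first call cannot return a vector. By Lemma 4.4 the computation terminates, so it halts inside Probe. Lemma 4.2 gives the claim. ∎

**Theorem 4.7.** *The algorithm* FixedPoint *is deterministic and uses*

$$(2+b/\log N)^{O(\log N)}$$

*evaluations and additional bit operations. Its working space is $O\big(N(b+\log N)^2\big)$ bits.*

*Proof.* Let $w=\log_2(1/\delta)=2b+6$. A call makes at most $193$ calls that decrease $k$, and at most one that keeps $k$ and halves $\theta$. A path from the root of the recursion tree contains at most $K$ calls of the first kind and at most $w$ of the second. The number of calls is therefore at most

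$$\sum_{j=0}^{K}\sum_{u=0}^{w}193^j\binom{u+j}{j}\le(K+1)(w+1)\,193^K\binom{w+K}{K}.$$

We have $\binom{w+K}{K}\le\big(e(1+w/K)\big)^K$ and $K=\Theta(\log N)$. So the number of calls is $(2+b/\log N)^{O(\log N)}$. Each call makes at most one evaluation of its own.

It remains to bound the sizes of the numbers. Every margin $\theta$ is a power of two, and a call that walks has $\theta\ge2\delta$. Thus all coordinates of all points are multiples of $\delta/32$. When a call passes on a point other than $q$, it moves by at most $3\theta$ and at least halves the margin. All points therefore lie within distance $6$ of the centre and have $O(b)$ bits per coordinate.

Every mass is $1/(2N)$ times at most $K$ factors from $\{\frac12,\frac54,\frac52\}$, so it has $O(\log N)$ bits. A call consequently performs $\mathrm{poly}(N,b)$ bit operations of its own, a factor absorbed by the stated bound. It stores $O(N(b+\log N))$ bits, and the recursion depth is at most $w+K+1$. ∎

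**Remark 4.8.** Suppose $F$ contracts by a factor $1-\eta$, and let $x^*$ be its fixed point. Then $\|x-x^*\|\le\|x-F(x)\|+(1-\eta)\|x-x^*\|$, so $\|x-x^*\|\le\varepsilon/\eta$. The fixed point itself can therefore be approximated to $c$ bits by taking $b=c+\lceil\log_2(1/\eta)\rceil$.

## 5. Algorithms for Computing Distances

An approximate fixed point of an undiscounted operator need not be near its least fixed point. Subsection 5.1 closes this gap by the standard method of vanishing discounts. Subsection 5.2 treats probabilistic automata, and Subsection 5.3 gives the reduction from stochastic games.

### 5.1. Exact Least Fixed Points

**Lemma 5.1.** *Let $H$ be a $D$-piecewise map on $[0,1]^N$ with least fixed point $x^*$. Put $E=(5D)^N$ and $\eta_0=1/(32E^4)$. For $0<\eta\le\eta_0$, let $x^\eta$ be the unique fixed point of $(1-\eta)H$. Then every coordinate of $x^*$ is a fraction with denominator at most $E$, and*

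$$\|x^\eta-x^*\|\le4E^2\eta.$$

*Proof.* We first show that $x^\eta\to x^*$ as $\eta\to0$. Iterating $(1-\eta)H$ from $x^*$ gives a decreasing sequence with limit $x^\eta$, so $x^\eta\le x^*$. Every limit point of $x^\eta$ as $\eta\to0$ is a fixed point of $H$ below $x^*$, and hence equals $x^*$. Moreover, $x^\eta$ is continuous in $\eta$, because $\|x^\eta-x^{\eta'}\|\le|\eta-\eta'|/\eta$.

Now fix $\eta$. In each coordinate, choose an affine piece that agrees with $H$ at $x^\eta$. This gives

$$\big(I-(1-\eta)P\big)x^\eta=(1-\eta)c,$$

where $P$ is nonnegative with row sums at most $1$. The matrix on the left is invertible.

Multiply each row by its denominator. By Cramer's rule, $x^\eta_i=f(\eta)/g(\eta)$ for integer polynomials $f,g$ with $g(\eta)\ne0$. In each row of either determinant, the absolute values of all coefficients sum to at most $5D$. So the absolute values of the coefficients of $f$ sum to at most $E$, and the same holds for $g$.

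Let $g_j\eta^j$ be the lowest nonzero term of $g$. If $f$ had a nonzero term of lower degree, then

$$|f(\eta)|\ge\eta^{j-1}(1-E\eta)>E\eta^j\ge|g(\eta)|,$$

contradicting $x^\eta_i\in[0,1]$. Hence

$$x_i^\eta=\frac{f_j+e_1}{g_j+e_2},\qquad |e_1|,|e_2|\le E\eta\le\tfrac12,$$

where $f_j,g_j$ are integers with $|f_j|\le E$ and $1\le|g_j|\le E$. It follows that

$$\Big|x^\eta_i-\frac{f_j}{g_j}\Big|=\frac{|e_1g_j-e_2f_j|}{|g_j|\,|g_j+e_2|}\le4E^2\eta\le\frac1{8E^2}.$$

Distinct fractions with denominators at most $E$ differ by at least $1/E^2$. By continuity of $x_i^\eta$, the fraction $f_j/g_j$ is therefore the same for all $\eta\in(0,\eta_0]$. Letting $\eta\to0$ shows that it equals $x^*_i$. ∎

### 5.2. Distances for Probabilistic Automata

**Algorithm 3.** Exact computation of the distance with operator $H$.

```
Distance(M)
1  N ← n², take D from Lemma 2.3, E ← (5D)^N, η ← 1/(32E⁴)
2  b ← the least integer with 2^(−b) ≤ η/(8E²)
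3  x ← the output of FixedPoint for F = (1 − η)H and ε = 2^(−b)
4  round each coordinate of x to the nearest fraction
   with denominator at most E, and return the result
```

**Theorem 5.2.** *Let $\mathcal M$ be a PA with $n\ge2$ states and discount factor $\lambda\in(0,1]$. Its simulation and bisimilarity distances, with or without combined transitions, can be computed exactly in deterministic time $|\mathcal M|^{O(\log n)}$ and polynomial space.*

*Proof.* Let $d$ be the distance in question. By Lemma 2.3, Lemma 5.1 applies to its operator. Theorem 4.6, Remark 4.8 and Lemma 5.1 give

$$\|x-d\|\le\|x-x^\eta\|+\|x^\eta-d\|\le\frac1{8E^2}+\frac1{8E^2}<\frac1{2E^2}.$$

Line 4 therefore returns $d$. The rounding takes polynomial time by continued fractions.

We have $b=O(N\log(5D))=\mathrm{poly}(|\mathcal M|)$ and $\log N=2\log n$. Each evaluation takes polynomial time by Lemma 2.3. The bounds now follow from Theorem 4.7. ∎

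### 5.3. Simple Stochastic Games

A *simple stochastic game* has two sinks, $0$ and $1$. Every other vertex $v$ has two successors $v_1,v_2$ and one of the types max, min and average. Its *value* $\mathrm{val}$ is the least fixed point of the operator $T$ on $[0,1]$-valued vectors defined as follows. At the sinks, $T(x)_0=0$ and $T(x)_1=1$. Elsewhere, $T(x)_v$ is the maximum, minimum or average of $x_{v_1}$ and $x_{v_2}$, according to the type of $v$.

The next construction is a quantitative use of the Boolean gadgets familiar from hardness proofs for bisimilarity; see [CBW12].

**Theorem 5.3.** *Computing the value of a simple stochastic game reduces in polynomial time to computing any one of the four undiscounted distances. This holds even for PAs with two actions, at most one transition per state and action, and probabilities in $\{0,\frac12,1\}$.*

*Proof.* For every vertex $v$ take two *main* states $v,v'$. For all main states $x,y$ and $j\in\{1,2\}$ take *auxiliary* states $[j,x]$ and $\langle x,y\rangle$, with transitions

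$$[j,x]\xrightarrow{\alpha_1}x,\qquad\langle x,y\rangle\xrightarrow{\alpha_1}x,\qquad\langle x,y\rangle\xrightarrow{\alpha_2}y.$$

The states of the sinks have no transitions. The other main states have the following ones.

- Type max: $v\xrightarrow{\alpha_j}v_j$ and $v'\xrightarrow{\alpha_j}v_j'$ for $j=1,2$.
- Type average: $v\xrightarrow{\alpha_1}\frac12[1,v_1]+\frac12[2,v_2]$ and $v'\xrightarrow{\alpha_1}\frac12[1,v_1']+\frac12[2,v_2']$.
- Type min: $v\xrightarrow{\alpha_1}\frac12\langle v_1,v_2\rangle+\frac12\langle v_1',v_2'\rangle$ and $v'\xrightarrow{\alpha_1}\frac12\langle v_1',v_2\rangle+\frac12\langle v_1,v_2'\rangle$.

Use one label for each of the three types, and one for each of the forms $[1,\cdot]$, $[2,\cdot]$ and $\langle\cdot,\cdot\rangle$. The states $0,0'$ share a further label. The states $1$ and $1'$ each have a label of their own.

Labels determine the enabled actions, no distribution uses $\bot$, and combined transitions add nothing. So the four operators agree on symmetric functions and preserve symmetry. They also preserve vanishing on the diagonal. By continuity, their least fixed points are the limits of iteration from $0$. The four distances are therefore a single function $d$.

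Call $e\in[0,1]^{S\times S}$ *regular* if it is symmetric, vanishes on the diagonal, equals $1$ on pairs with different labels, and satisfies

$$e([j,x],[j,y])=e(x,y),\qquad e(\langle x,y\rangle,\langle\tilde x,\tilde y\rangle)=\max\{e(x,\tilde x),e(y,\tilde y)\}.$$

These are the fixed point equations for equally labelled auxiliary states, so $d$ is regular. Write $\hat e_v=e(v,v')$. We claim that every regular $e$ satisfies

$$H(e)(v,v')=T(\hat e)_v.\tag{6}$$

This is immediate for sinks and for type max. For the other two types, every coupling is a convex combination of the two perfect matchings between the supports. For type average, these matchings cost $\frac12(\hat e_{v_1}+\hat e_{v_2})$ and $1$. For type min, they cost $\hat e_{v_1}$ and $\hat e_{v_2}$. This proves (6).

By (6), $\hat d$ is a fixed point of $T$, so $\hat d\ge\mathrm{val}$.

For the converse, define $e$ on main states by $e(v,v')=e(v',v)=\mathrm{val}_v$, with $0$ on the diagonal and $1$ elsewhere. Extend it to a regular function by the rules above. Then $H(e)$ and $e$ agree on the pairs $(v,v')$ and $(v',v)$, by (6) and symmetry. They also agree on the diagonal and on pairs of auxiliary states. On all remaining pairs $e=1$. Hence $H(e)\le e$, so $d\le e$ and $\hat d\le\mathrm{val}$. ∎

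## 6. Conclusion and Future Work

We have given a deterministic quasi-polynomial algorithm for approximate fixed points of arbitrary nonexpansive maps in the maximum norm. It computes the simulation and bisimilarity distances of probabilistic automata exactly in time $|\mathcal M|^{O(\log n)}$. The underlying flow problems and linear programs are used only as subroutines.

The constants in the exponent are large, and we make no claim of practical efficiency. The main remaining question is whether polynomial time is possible. By Theorem 5.3, a positive answer even for automata with fair coins would give a polynomial algorithm for simple stochastic games.

## References

- [AMRS08] L. de Alfaro, R. Majumdar, V. Raman, M. Stoelinga. Game refinement relations and metrics. *LMCS* 4(3), 2008.
- [BBL+21] G. Bacci, G. Bacci, K. G. Larsen, R. Mardare, Q. Tang, F. van Breugel. Computing probabilistic bisimilarity distances for probabilistic automata. *LMCS* 17(1), 2021.
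- [BEM00] C. Baier, B. Engelen, M. Majster-Cederbaum. Deciding bisimilarity and similarity for probabilistic processes. *JCSS* 60(1), 2000.
- [BW14] F. van Breugel, J. Worrell. The complexity of computing a bisimilarity pseudometric on probabilistic automata. In *Horizons of the Mind*, LNCS 8464, 2014.
- [CAMR08] K. Chatterjee, L. de Alfaro, R. Majumdar, V. Raman. Algorithms for game metrics. *FSTTCS*, 2008.
- [CBW12] D. Chen, F. van Breugel, J. Worrell. On the complexity of computing probabilistic bisimilarity. *FoSSaCS*, 2012.
- [CJK+17] C. Calude, S. Jain, B. Khoussainov, W. Li, F. Stephan. Deciding parity games in quasipolynomial time. *STOC*, 2017.
- [CLY24] X. Chen, Y. Li, M. Yannakakis. Computing a fixed point of contraction maps in polynomial queries. *STOC*, 2024.
- [Con92] A. Condon. The complexity of stochastic games. *Information and Computation* 96(2), 1992.
- [DCPP06] Y. Deng, T. Chothia, C. Palamidessi, J. Pang. Metrics for action-labelled quantitative transition systems. *ENTCS* 153(2), 2006.
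- [DGJP04] J. Desharnais, V. Gupta, R. Jagadeesan, P. Panangaden. Metrics for labelled Markov processes. *TCS* 318(3), 2004.
- [FH26] A. Feodorov, S. Haslebacher. Faster approximate fixed points of $\ell_\infty$-contractions. Preprint, 2026 (cited from memory).
- [Fu12] H. Fu. Computing game metrics on Markov decision processes. *ICALP*, 2012.
- [GM24] J. F. Groote, J. Martens. A quadratic lower bound for simulation. arXiv:2411.14067, 2024.
- [JL91] B. Jonsson, K. G. Larsen. Specification and refinement of probabilistic processes. *LICS*, 1991.
- [Ope26] OpenAI. Deterministic quasi-polynomial-time mean-payoff games. Preprint, 2026 (cited from memory).
- [Par19] P. Parys. Parity games: Zielonka's algorithm in quasi-polynomial time. *MFCS*, 2019.
- [SL95] R. Segala, N. Lynch. Probabilistic simulations for probabilistic processes. *Nordic Journal of Computing* 2(2), 1995.
- [SS03] S. Shellman, K. Sikorski. A recursive algorithm for the infinity-norm fixed point problem. *Journal of Complexity* 19(6), 2003.
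- [ZHEJ08] L. Zhang, H. Hermanns, F. Eisenbrand, D. N. Jansen. Flow faster: efficient decision algorithms for probabilistic simulations. *LMCS* 4(4:6), 2008.
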